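\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ran}{Ran}

\title[Singularities of harmonic maps in dimension seven]
{Stability inequality, equator map and singularities of harmonic maps in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider harmonic maps from a seven-dimensional domain into a round sphere. We prove that the equator map $x/|x|$ is the only possible singularity in two cases: for minimizers with values in a closed hemisphere of any dimension, and for stable stationary maps into $S^k$ with $k\geq100$. For the same targets we determine all entire minimizers on $\R^7$. The proof combines an averaged stability inequality with a gap argument based on spherical harmonics.
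\end{abstract}
\maketitle

{\small\tableofcontents}

\section{Introduction}

Harmonic maps from an open set $\Omega\subset\R^n$ into the unit sphere $S^k\subset\R^{k+1}$ are the critical points of the Dirichlet energy, that is, the weak solutions of
\begin{equation}\label{HM}
-\Delta u=|\nabla u|^2u,\qquad |u|=1 .
\end{equation}
Even minimizers may be discontinuous. Near a singular point they are described by \emph{tangent maps}, which are solutions of the form $\omega(x/|x|)$ with $\omega:S^{n-1}\to S^k$ harmonic \cite{SU1}.

Dimension seven plays a special role. In 1983 W.~J\"ager and H.~Kaul \cite{JK2} found that the \emph{equator map} $x\mapsto(x/|x|,0)$ from $\R^n$ to $S^n$ is minimizing exactly when $n\geq7$. Soon afterwards R.~Schoen and K.~Uhlenbeck \cite{SU2}, and M.~Giaquinta and J.~Sou\v cek \cite{GS}, proved that minimizers with values in a closed hemisphere are smooth for $n\leq6$ and have isolated singularities for $n=7$. The same holds for stable stationary maps into the whole sphere $S^k$. This is due to F.-H.~Lin and C.~Wang \cite{LW} for $k\geq10$, and was recently extended to $k\geq7$ by X.~Li \cite{Li1}.

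These results locate the first singularities but do not identify them. The natural question, parallel to the classification of minimizing hypercones in $\R^8$, is whether the equator map is the only tangent map in $\R^7$. Few classification theorems of this kind are available; see the account in \cite{GGZ}. They concern maps $\R^3\to S^2$ \cite{BCL}, maps $\R^4\to S^3$ \cite{Na}, and maps from $\R^3$ or $\R^4$ into $\mathbb{C}P^m$ with an isolated singularity \cite{GGZ}. In dimension seven the closest result we know is again due to Li \cite{Li2}. For \emph{generic} boundary data, he shows that only $x/|x|$ occurs if $k=6$ and that no singularity occurs if $k\geq7$. This leaves open which singularities exist.

Here we answer the question for hemispheres of every dimension and for all but finitely many spheres. We prove that every singularity of a minimizer into a closed hemisphere, and of a stable stationary map into $S^k$ with $k\geq100$, is asymptotic to a rotated equator map (Theorem \ref{main}). No assumption of symmetry, genericity, degree or Morse index is made. For the same targets, we show that a nonconstant entire minimizer on $\R^7$ is an equator map or one of the smooth rotationally symmetric maps of J\"ager and Kaul (Theorem \ref{entire}). The bound $k\geq100$ comes from our estimates. For smaller spheres we prove only that any other stable tangent map, smooth off the origin, must span $\R^{k+1}$ (Corollary \ref{nonfull}). Whether such maps exist for $6\leq k\leq99$ is not decided here.

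We follow the scheme by which G.~Panati and A.~Pisante, in their study of Wannier functions, ruled out minimizing tangent maps from $\R^3$ into $\mathcal U(2)$ and $\mathcal U(3)$ \cite[Appendix A]{PP}; see \cite{Kr} for general compact groups. They average the second variation over projections of constant vectors, as in \cite{SU2}, to bound the energy of $\omega$. They then identify the harmonic maps below that bound, using the quantization of energy for harmonic two-spheres. In our setting the first step shows that the mean energy density of $\omega$ is at most about $25/4$, against the value $6$ of the equator. The second step needs a replacement, since there are other harmonic maps on $S^6$ below this level \cite{BC,CW}. We therefore keep a scalar weight in the averaged inequality and adapt it to the linear part of $\omega$.

Three devices are taken from \cite{Li1}, where they serve to prove constancy in lower dimensions: averaging only over directions missed by the linear part, correcting by the mean value of $\omega$, and coupling the conformal fields of domain and target. The main additions are two weights. The first, together with the stress-energy tensor, prevents the linear part from degenerating (Proposition \ref{nondeg}). The second has the form $1-\omega\cdot Bx$, and its second variation can be computed exactly (Proposition \ref{comparison}). It forces $\omega$ to coincide with its linear part.

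\section{Tangent maps and their links}

\subsection{Stable harmonic maps and blow-up}

A map $u\in W^{1,2}_{\rm loc}(\Omega;S^k)$ is a \emph{local minimizer} if no compactly supported modification decreases its energy. A weak solution of \eqref{HM} is \emph{stationary} if it is also critical for inner variations. It is \emph{stable} if
\begin{equation}\label{stable}
\int_\Omega|\nabla V|^2-|\nabla u|^2|V|^2\geq0
\end{equation}
for every compactly supported $V\in W^{1,2}\cap L^\infty(\Omega;\R^{k+1})$ with $V\cdot u=0$. Local minimizers are stable and stationary. We shall use the following known facts.

\begin{proposition}\label{known}
For stable stationary maps from open subsets of $\R^7$ into $S^k$, $k\geq10$, the following hold.
\begin{enumerate}
\item[(a)] A sequence with locally bounded energy subconverges in $W^{1,2}_{\rm loc}$ to a stable stationary map, smoothly away from the singular set of the limit. Blow-up limits at a singular point are nonconstant and homogeneous of degree zero. So are the blow-down limits of a nonconstant entire map with $\int_{B_R}|\nabla u|^2\leq CR^5$ \cite{SU1,Ev,HW}.
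\item[(b)] The singular set is discrete. In particular, homogeneous maps are smooth off the origin \cite{SU2,LW}.
\item[(c)] The blow-up limit at a singular point is unique \cite{Si1}.
\end{enumerate}
\end{proposition}

On $S^6$ we write $\av{\cdot}$ for the mean value and $\|\cdot\|$ for the corresponding $L^2$ norm. For a smooth harmonic map $\omega:S^6\to S^k$ we set $e=|\nabla\omega|^2$, so that $-\Delta\omega=e\,\omega$. For scalar or vector valued functions we define
\[
\Q(F,G)=\av{\nabla F\cdot\nabla G+\left(\tfrac{25}4-e\right)F\cdot G},\qquad\Q(F)=\Q(F,F).
\]

\begin{definition}
A \textbf{stable link} is a nonconstant smooth harmonic map $\omega:S^6\to S^k$ such that $\Q(V)\geq0$ for every smooth $V$ with $V\cdot\omega=0$. An \textbf{equator} is the restriction to $S^6$ of a linear isometry $N:\R^7\to\R^{k+1}$.
\end{definition}

The number $25/4$ is the Hardy constant of $\R^7$. Separating variables in \eqref{stable} shows that a nonconstant smooth $\omega$ is a stable link whenever $\omega(x/|x|)$ is stable \cite[Lemma 1.3]{SU2}. Equators are stable links, so our question reads as follows.

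\begin{problem}\label{problem}
Is every stable link an equator?
\end{problem}

\subsection{Spherical harmonics and moments of the energy density}

From here until the end of the proof of Theorem \ref{rigidity} we make the following assumption.

\smallskip
\noindent\textbf{Assumption:} $\omega:S^6\to S^k$ is a stable link and $k\geq100$.
\smallskip

The eigenvalues of $-\Delta$ on $S^6$ are $0,6,14,24,\dots$ Write
\[
\omega=\bar\omega+Mx+z ,
\]
where $\bar\omega=\av\omega$, $M$ is linear, and $z$ is orthogonal to the affine functions. Let $a_1,\dots,a_{k+1}$ be the standard basis of $\R^{k+1}$. After orthogonal changes of coordinates in domain and target,
\[
Mx=\sum_{j=1}^7\sigma_jx_ja_j,\qquad\sigma_j\geq0 .
\]
For the components of $z$ put $d_i=\|\nabla z_i\|^2-6\|z_i\|^2$. Since $\|\nabla z_i\|^2\geq14\|z_i\|^2$,
\begin{equation}\label{gap}
\|z_i\|^2\leq\tfrac18d_i,\qquad\|\nabla z_i\|^2\leq\tfrac74d_i .
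\end{equation}
We set
\[
d'=\sum_{i\leq7}d_i,\quad d''=\sum_{i\geq8}d_i,\quad d=d'+d'',\quad m=|\bar\omega|^2,\quad E=\av e,\quad\delta=E-6 .
\]
From $|\omega|=1$ and $E=\frac67\sum\sigma_j^2+\|\nabla z\|^2$ we obtain
\begin{equation}\label{parseval}
m+\tfrac17\sum_j\sigma_j^2+\|z\|^2=1,\qquad E=6(1-m)+d,\qquad\delta=d-6m .
\end{equation}
Finally, let $\partial_j\omega=d\omega(\nabla x_j)$. This is the restriction to $S^6$ of the $j$-th partial derivative of $\omega(x/|x|)$.

\begin{lemma}\label{moments}
For $1\leq j\leq7$ one has
\begin{gather}
\av{e\,\omega}=0,\qquad\av{e\,x_j\omega}=\av{\partial_j\omega}=6\av{x_j\omega}=\tfrac67\sigma_ja_j,\label{mom1}\\
\av{e\,x_j}=0,\qquad5\av{e\,x_j^2}=E-2\|\partial_j\omega\|^2,\label{mom2}\\
\|\partial_j\omega\|^2=\sigma_j^2-\tfrac17+r_j,\quad\text{where }r_j\geq0\text{ and }\sum_jr_j\leq\tfrac{15}8d+m.\label{mom3}
\end{gather}
\end{lemma}

\begin{proof}
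Testing $-\Delta\omega=e\,\omega$ with $1$ and with $x_j$ gives \eqref{mom1}.

Let $g$ be the round metric of $S^6$ and $h$ the pull-back by $\omega$ of the metric of $S^k$. The stress-energy tensor $h-\frac12e\,g$ is divergence free \cite{BE}, so $\av{h\cdot\nabla^2\psi}=\frac12\av{e\,\Delta\psi}$ for every function $\psi$. We have $\nabla^2x_j=-x_jg$, $\nabla^2x_j^2=2\,dx_j\otimes dx_j-2x_j^2g$ and $\Delta x_j^2=2-14x_j^2$. The choices $\psi=x_j$ and $\psi=x_j^2$ yield \eqref{mom2}.

By \eqref{mom1}, the function $\partial_j\omega+x_j\omega$ has mean $\sigma_ja_j$. Its squared norm is $\|\partial_j\omega\|^2+\frac17$, so $r_j$ is its variance and is nonnegative. Since $\sum_j|\partial_j\omega|^2=e$, \eqref{parseval} gives $\sum_jr_j=d+m+7\|z\|^2$. Now use \eqref{gap}.
\end{proof}

\section{The stability inequality}

\subsection{Averaging over the normal directions}

Let $a_i^\top=a_i-\omega_i\omega$ be the projection of $a_i$ onto $T_\omega S^k$. For a smooth scalar function $f$ we have $|a_i^\top|^2=1-\omega_i^2$ and
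\[
|\nabla(fa_i^\top)|^2=|\nabla f|^2(1-\omega_i^2)+f^2\left(|\nabla\omega_i|^2+e\,\omega_i^2\right)-\omega_i\nabla\omega_i\cdot\nabla f^2 .
\]
Integrating the last term by parts and using the equation, we find
\begin{equation}\label{fa}
\Q(fa_i^\top)=\Q(f)-\av{\left(|\nabla f|^2+\tfrac{25}4f^2\right)\omega_i^2}+\av{f^2\left(2|\nabla\omega_i|^2+e\,\omega_i^2\right)} .
\end{equation}
The equation also gives $\av{e\,\omega_i^2}=\|\nabla\omega_i\|^2$.

\begin{proposition}[Averaged stability inequality]
For every $f\in C^\infty(S^6)$,
\begin{equation}\label{scalar}
\Q(f)\geq-0.06\,d''\,\|f\|_\infty^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $i\geq8$ we have $\nabla\omega_i=\nabla z_i$. Stability, \eqref{fa} and \eqref{gap} then give
\[
0\leq\Q(f)+3\|f\|_\infty^2\|\nabla z_i\|^2\leq\Q(f)+\tfrac{21}4\|f\|_\infty^2d_i .
\]
Average over these $k-6$ indices, and note that $21/(4(k-6))\leq0.06$.
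\end{proof}

This is the only estimate in which the size of $k$ enters.

\subsection{The conformal fields}

At an equator, $a_j^\top=\partial_j\omega$ for $j\leq7$. We use the difference of these two fields as a variation, and set
\[
G(\sigma)=\tfrac1{14}(1-\sigma)(1+55\sigma).
\]

\begin{lemma}\label{conformal}
For $1\leq j\leq7$ one has $G(\sigma_j)+\delta\leq\frac{143}{32}d_j+\frac94r_j$.
\end{lemma}

\begin{proof}
We have $\|\nabla\omega_j\|^2=\frac67\sigma_j^2+d_j+6\|z_j\|^2$ and $\|\omega_j\|^2\geq\frac17\sigma_j^2+\|z_j\|^2$. By \eqref{fa} with $f=1$, and by \eqref{gap},
\[
\Q(a_j^\top)=\tfrac14-\delta+3\|\nabla\omega_j\|^2-\tfrac{25}4\|\omega_j\|^2\leq\tfrac14-\delta+\tfrac{47}{28}\sigma_j^2+\tfrac{143}{32}d_j .
\]
Differentiate \eqref{HM} for $\omega(x/|x|)$ with respect to $x_j$. Since $\Delta|x|^{-1}=-4|x|^{-3}$ in $\R^7$, the vector $(\Delta+e-4)\partial_j\omega$ is parallel to $\omega$, as in \cite{Xin}. Hence $\Q(\partial_j\omega,V)=\frac94\av{\partial_j\omega\cdot V}$ whenever $V\cdot\omega=0$. By \eqref{mom1} and \eqref{mom3},
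\begin{align*}
0\leq\Q(a_j^\top-\partial_j\omega)&=\Q(a_j^\top)-\tfrac{27}7\sigma_j+\tfrac94\left(\sigma_j^2-\tfrac17+r_j\right)\\
&\leq-G(\sigma_j)-\delta+\tfrac{143}{32}d_j+\tfrac94r_j .\qedhere
\end{align*}
\end{proof}

\subsection{Comparison with a linear map}

The next estimate bounds the energy excess by a fraction of itself, plus terms that measure how far $M$ is from an isometry.

\begin{proposition}\label{comparison}
Let $0\leq b_j\leq b$ for $1\leq j\leq7$. Put $\tau_j=b_j\sigma_j$ and $\bar\tau=\frac17\sum_j\tau_j$. Then
\begin{equation}\label{comp}
\delta\leq\tfrac35b^2(d'+4m)+0.06\,(1+b)^2d''+0.51\sum_j(\tau_j-\bar\tau)^2+\tfrac14(1-\bar\tau)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Define $v:S^6\to\R^7$ by $v_j=b_j\omega_j$. Split it as $v=\varphi x+\beta$, where $\varphi=v\cdot x$ and $\beta$ is tangent to $S^6$. By \eqref{mom1}, $\av\varphi=\bar\tau$ and $\av{e\varphi}=6\av\varphi$, so $\Q(1,\varphi)=\frac14\av\varphi$. Since $\Delta v=-ev$ and $\sum_j\nabla v_j\cdot\nabla x_j=\dive\beta+6\varphi$, we have
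\[
\Delta\varphi=(6-e)\varphi+2\dive\beta .
\]
Multiplying by $\varphi$ and integrating gives $\Q(\varphi)=2\av{\beta\cdot\nabla\varphi}+\frac14\|\varphi\|^2$. As $\Q(1)=\frac14-\delta$, we reach the identity
\begin{equation}\label{identity}
\Q(1-\varphi)=-\delta+2\av{\beta\cdot\nabla\varphi}+\tfrac14\|\varphi-\bar\tau\|^2+\tfrac14(1-\bar\tau)^2 .
\end{equation}
We estimate the two middle terms by Lemma \ref{korn}. The mean of $v$ satisfies $|\bar v|^2\leq b^2m$, its linear part is ${\rm diag}(\tau_j)$, and its remainder has components $b_jz_j$. So these terms add up to at most $\frac35b^2(d'+4m)+0.51\sum_j(\tau_j-\bar\tau)^2$. Since $\|1-\varphi\|_\infty\leq1+b$, the claim follows from \eqref{scalar}.
\end{proof}

\section{Rigidity of stable links}

In this section we solve Problem \ref{problem} for $k\geq100$. We first show that the mean value of $\omega$ is small, and then that $M$ is far from singular. The inequalities of the previous section then leave room only for an equator.

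\subsection{The mean value}

\begin{proposition}\label{mean}
One has $d\leq\frac13$, $\delta\geq0$, and
\begin{equation}\label{mbounds}
m\leq0.018\,d'+0.031\,d'',\qquad m\leq0.00124+0.018\,d'',\qquad m\leq0.003 .
\end{equation}
\end{proposition}

\begin{proof}
Take $f=1-\bar\omega\cdot\omega$ in \eqref{scalar}; compare \cite{Li1}. The function $\bar\omega\cdot\omega$ lies in the kernel of $\Delta+e$, so $\Q(f)=-E+\frac{25}4\|f\|^2$. Moreover $\|f\|^2\leq1-m$ and $\|f\|_\infty\leq2$. By \eqref{parseval} we get $0.76\,d\leq\frac14(1-m)$, hence
\begin{equation}\label{dsmall}
d\leq\tfrac13(1-m),\qquad19\,d\leq E\leq\tfrac{19}3 .
\end{equation}

Next we bound $E$ from below. Let $\Sigma=\sum_j\sigma_j^2$. By \eqref{mom1}, the Cauchy--Schwarz inequality and \eqref{mom2},
\[
\left(\tfrac67\Sigma\right)^2=\av{e\,\omega\cdot Mx}^2\leq E\av{e|Mx|^2}\leq\tfrac15E^2\Sigma .
\]
Thus $E=\frac67\Sigma+\|\nabla z\|^2\leq\frac7{30}E^2+\frac7{76}E$. Since $\omega$ is nonconstant, it follows that $E\geq3.8$.

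By \eqref{mom2} and \eqref{mom3}, $\sigma_j^2\leq\frac E2+\frac17<4$, so $|z|\leq4$. Write $\bar\omega=\sqrt m\,c$ with $|c|=1$, and put $\zeta=c\cdot z$. Since $\av{e\,\omega}=0$ and $\av{e\,x}=0$, we have $\Q(1,\zeta)=E\sqrt m$. By \eqref{gap}, $\Q(\zeta)\leq\frac{81}{32}d$. Apply \eqref{scalar} to $f=s+t\zeta$, for which $\|f\|_\infty^2\leq2s^2+32t^2$. For all real $s,t$ we obtain
\[
Ps^2+2E\sqrt m\,st+Kt^2\geq0,\qquad P=\tfrac14-\delta+0.12\,d'',\quad K=2.54\,d'+4.46\,d'' .
\]
Therefore $P\geq0$ and
\begin{equation}\label{PK}
E^2m\leq PK .
\end{equation}

We use \eqref{PK} repeatedly. By \eqref{parseval} and \eqref{dsmall}, $P\leq\frac14+6m$ and $K\leq0.235\,E$. So $3.8\,m\leq0.059+1.41\,m$, which gives $m\leq0.025$. Then $E\geq5.85$ and $P\leq0.4$, whence $m\leq0.06\,d$ and $\delta\geq0.64\,d\geq0$. Now $E\geq6$ and $P\leq\frac14$, so $m\leq K/144$. This gives the first bound in \eqref{mbounds}.

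That bound implies $P\leq\frac14-\eta$, where $\eta=0.892\,d'+0.694\,d''$. We also have $K\leq2.85\,\eta+2.5\,d''$ and $K\leq6.5\,\eta$. Since $\eta(\frac14-\eta)\leq\frac1{64}$, \eqref{PK} yields
\[
36\,m\leq\tfrac{2.85}{64}+\tfrac{2.5}4d''\qquad\text{and}\qquad36\,m\leq\tfrac{6.5}{64},
\]
and the other two bounds follow.
\end{proof}

\begin{corollary}
For every nonempty $J\subset\{1,\dots,7\}$,
\begin{equation}\label{Gsum}
\sum_{j\in J}G(\sigma_j)\leq7.7\,d'+3.3\,d''+8.25\,m .
\end{equation}
\end{corollary}

\begin{proof}
Sum Lemma \ref{conformal} over $J$. By \eqref{mom3} and $\delta\geq0$, the left side of \eqref{Gsum} is at most $\frac{143}{32}d'+\frac{135}{32}d+\frac94m-\delta$. Substitute $\delta=d-6m$.
\end{proof}

\subsection{Nondegeneracy of the linear part}

If $\partial_j\omega$ is small, \eqref{mom2} says that the energy accumulates towards the poles $x_j=\pm1$. A weight that is larger there detects an instability.

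\begin{proposition}\label{nondeg}
For $1\leq j\leq7$ one has $\sigma_j>\frac13$ and
\begin{equation}\label{lower}
\sigma_j^2\geq0.252-\tfrac18d'-0.56\,d'' .
\end{equation}
\end{proposition}

\begin{proof}
Let $s=x_j^2$ and $f=\sqrt{1+2s}$. The means of $s,s^2,s^3,s^4$ are $\frac17,\frac1{21},\frac5{231},\frac5{429}$. Since
\[
(1+2s)\left(1-\tfrac32s+s^2\right)=1+2s\left(s-\tfrac12\right)^2\geq1,
\]
we have
\[
\|\nabla f\|^2=4\av{\frac{s(1-s)}{1+2s}}\leq4\av{s(1-s)\left(1-\tfrac32s+s^2\right)}=\frac{796}{3003}.
\]
By \eqref{mom2} and \eqref{mom3}, $\av{ef^2}=\frac75E-\frac45(\sigma_j^2-\frac17+r_j)$. Also $\|f\|^2=\frac97$ and $\|f\|_\infty^2=3$. Hence \eqref{scalar} gives
\[
-0.18\,d''\leq\left(\tfrac{796}{3003}+\tfrac{225}{28}-\tfrac{42}5-\tfrac4{35}\right)-\tfrac75\delta+\tfrac45(\sigma_j^2+r_j).
\]
The constant in brackets is less than $-0.2135$. Inserting $r_j\leq\frac{15}8d+m$ and $\delta=d-6m$, we get
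\[
\sigma_j^2\geq0.2668-\tfrac18d'-0.35\,d''-11.5\,m .
\]
The second bound in \eqref{mbounds} gives \eqref{lower}. The third one, with $d\leq\frac13$, gives $\sigma_j^2\geq0.115>\frac19$.
\end{proof}

\subsection{The gap argument}

We can now prove the main result of the section.

\begin{theorem}\label{rigidity}
If $k\geq100$, every stable link $\omega:S^6\to S^k$ is an equator.
\end{theorem}

\begin{proof}
Let $\sigma=\min_j\sigma_j$. By Proposition \ref{nondeg} and \eqref{parseval}, $\frac13<\sigma\leq1$.

\smallskip\noindent
\textbf{Case I: $\sigma<\frac45$.} We show that this case does not occur. Let $J=\{j:\sigma_j<\frac45\}$ and $s_j=\max\{\frac45-\sigma_j,0\}$, and put $S=\sum_js_j$. In Proposition \ref{comparison} take $b=\frac34$, with $b_j=\frac34$ for $j\in J$ and $b_j=3/(5\sigma_j)$ otherwise. Then $\tau_j=\frac35-\frac34s_j$. Since $S^2\geq\sum_js_j^2$, the last two terms of \eqref{comp} add up to
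\begin{align*}
0.51\cdot\tfrac9{16}\Big(\sum_js_j^2-\tfrac17S^2\Big)+\tfrac14\left(\tfrac25+\tfrac3{28}S\right)^2
&\leq0.04+0.022\,S+0.287\sum_js_j^2-0.038\,S^2\\
&\leq0.04+\sum_{j\in J}\left(\tfrac14s_j^2+0.022\,s_j\right).
\end{align*}
As $\delta=d-6m$, \eqref{comp} implies
\begin{equation}\label{upperL}
L:=0.6625\,d'+0.816\,d''-7.35\,m\leq0.04+\sum_{j\in J}\left(\tfrac14s_j^2+0.022\,s_j\right).
\end{equation}
On the other hand, comparing coefficients,
\[
L\geq0.081\,(7.7\,d'+3.3\,d''+8.25\,m)+0.3\left(\tfrac18d'+0.56\,d''\right)+(0.38\,d''-8.02\,m).
\]
The first bracket is at least $\sum_JG(\sigma_j)$, by \eqref{Gsum}. The second is at least $\max\{0.252-\sigma^2,0\}$, by \eqref{lower}. The third is at least $-0.01$, by the second bound in \eqref{mbounds}. Together with \eqref{upperL}, this gives
\begin{equation}\label{contra}
\sum_{j\in J}H(\sigma_j)+0.3\max\{0.252-\sigma^2,0\}\leq0.05,
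\end{equation}
where
\[
H(t)=0.081\,G(t)-\tfrac14\left(\tfrac45-t\right)^2-0.022\left(\tfrac45-t\right).
\]
The polynomial $H$ is concave. From $G(\frac13)=\frac{58}{63}$, $G(\frac12)=\frac{57}{56}$ and $G(\frac45)=\frac9{14}$ we compute
\[
H(\tfrac13)>0.009,\qquad H(\tfrac12)>0.053,\qquad H(\tfrac45)>0.052 .
\]
So every term of the sum in \eqref{contra} is positive, and $H>0.05$ on $[\frac12,\frac45]$. The concave function $H(t)+0.3\,(0.252-t^2)$ exceeds $0.051$ at $t=\frac13$ and at $t=\frac12$, hence on $[\frac13,\frac12]$. Whichever of the two intervals contains $\sigma$, \eqref{contra} is violated.

\smallskip\noindent
\textbf{Case II: $\sigma\geq\frac45$.} Take $b=1$ and $b_j=\sigma/\sigma_j$, so that $\tau_j=\sigma$ for all $j$. Then \eqref{comp} and the first bound in \eqref{mbounds} give
\[
\tfrac15d\leq0.4\,d'+0.76\,d''-8.4\,m\leq\tfrac14(1-\sigma)^2 .
\]
By the same bound, the right side of \eqref{Gsum} is at most $8d$. Hence
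\[
3(1-\sigma)\leq G(\sigma)\leq8d\leq10(1-\sigma)^2\leq2(1-\sigma).
\]
Thus $\sigma=1$. By \eqref{parseval}, all $\sigma_j$ equal $1$, $\bar\omega=0$ and $z=0$. So $\omega=Mx$ is an equator.
\end{proof}

\begin{corollary}\label{nonfull}
Let $k\geq1$, and let $\omega:S^6\to S^k$ be a nonconstant smooth harmonic map which is not an equator. Then the lowest eigenvalue of $-\Delta-|\nabla\omega|^2$ is less than $-\frac{25}4$. In particular, for every $k$, a stable link contained in a proper linear subspace of $\R^{k+1}$ is an equator.
\end{corollary}

\begin{proof}
If $\Q\geq0$ on scalar functions, then $\Q\geq0$ on vector valued ones. So $\omega$ is a stable link in every larger sphere, and Theorem \ref{rigidity} applies. If $\omega$ is a stable link orthogonal to a unit vector $a$, then $\Q(f)=\Q(fa)\geq0$ for all scalar $f$.
\end{proof}

\section{Singularities and entire minimizers in dimension seven}

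We write $S^k_+=\{y\in S^k:y_{k+1}\geq0\}$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\R^7$ be open. Assume either that $k\geq1$ and $u$ is a local minimizer in $W^{1,2}_{\rm loc}(\Omega;S^k_+)$, or that $k\geq100$ and $u:\Omega\to S^k$ is a stable stationary harmonic map. Then for every singular point $x_0$ there is a linear isometry $N:\R^7\to\R^{k+1}$ such that
\[
u(x_0+rx)\longrightarrow N\frac{x}{|x|}\qquad\text{as }r\to0,
\]
smoothly on compact subsets of $\R^7\setminus\{0\}$. In particular, local minimizers into $S^k_+$ are smooth if $k\leq6$.
\end{theorem}

We expect the conclusion to hold for stable stationary maps into $S^k$ for all $k\geq7$.

\begin{proof}
A local minimizer into $S^k_+$ is also a local minimizer into $S^l$ for every $l\geq k$. Indeed, replacing the components $(v_{k+1},\dots,v_{l+1})$ of a competitor by their modulus does not increase the energy. So the first case reduces to the second.

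In the second case, Proposition \ref{known} shows that the rescaled maps converge to $\omega(x/|x|)$ for a stable link $\omega$. By Theorem \ref{rigidity}, $\omega$ is an equator. Finally, a great $6$-sphere contained in $S^k_+$ lies in its boundary, which requires $k\geq7$.
\end{proof}

\begin{remark}[\textbf{Higher dimensions}]
Let $\Omega\subset\R^n$ with $n\geq8$, and keep the other hypotheses. By the usual stratification \cite[Chapter 3]{Si2}, outside a set of dimension at most $n-8$ every singular point has a tangent map depending on only seven variables $x'$. By Theorem \ref{main} this tangent map is $Nx'/|x'|$.
\end{remark}

We turn to entire solutions. Let $\vartheta$ be the solution of
\begin{equation}\label{ode}
\vartheta''+\frac6r\vartheta'=\frac3{r^2}\sin2\vartheta,\qquad\vartheta(0)=0,\quad\vartheta'(0)=1 .
\end{equation}
It increases to $\pi/2$, and both maps in the next statement are local minimizers \cite{JK2}. The passage from the behaviour at infinity to symmetry is modelled on the work of Simon and Solomon \cite{SS} on minimal hypersurfaces. A related result for maps $\R^n\to S^{n-1}$, in which the blow-down is assumed to be $x/|x|$, is in \cite{Li2}.

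\begin{theorem}\label{entire}
Let $u$ be a nonconstant local minimizer on $\R^7$ with values in $S^k_+$, $k\geq1$, or in $S^k$, $k\geq100$. Then, after a translation and a dilation of $\R^7$,
\[
u(x)=N\frac x{|x|}\qquad\text{or}\qquad u(x)=\sin\vartheta(|x|)\,N\frac x{|x|}+\cos\vartheta(|x|)\,a,
\]
where $N:\R^7\to\R^{k+1}$ is a linear isometry and $a$ is a unit vector orthogonal to $\Ran N$.
\end{theorem}

\begin{proof}
As before, we may take the target to be $S^k$ with $k\geq100$. Summing \eqref{stable} over the fields $V=\chi\,(a_i-u_iu)$, with $\chi$ a cut-off function, gives $(k-2)\int\chi^2|\nabla u|^2\leq k\int|\nabla\chi|^2$. Hence $\int_{B_R}|\nabla u|^2\leq CR^5$. By Proposition \ref{known} and Theorem \ref{rigidity}, the link of every blow-down is an equator. So Lemma \ref{asymptotics} applies, and after a translation
\begin{equation}\label{expansion}
u=u_0+|x|^{-\gamma}\nu+O(|x|^{-\gamma-1/2}),\qquad u_0=N\frac x{|x|},
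\end{equation}
with $\nu\perp\Ran N$ and $\gamma\in\{2,3\}$, where $\gamma=3$ if $\nu=0$.

Suppose first that $\nu=0$, and let $w=u-u_0$. Since $\partial_ru_0=0$, every sphere valued $v\in W^{1,2}(B_{2R})$ satisfies
\[
\int_{B_{2R}}|\nabla v|^2-|\nabla u_0|^2=\int_{B_{2R}}|\nabla(v-u_0)|^2-\frac6{|x|^2}|v-u_0|^2 .
\]
For large $R$, compare $u$ with $(u-\chi w)/|u-\chi w|$, where $\chi$ is a standard cut-off supported in $B_{2R}$ and equal to $1$ on $B_R$. Minimality gives
\[
\int_{B_{2R}}|\nabla w|^2-6|x|^{-2}|w|^2\leq CR^{-2}.
\]
Let $R\to\infty$. Since $6<\frac{25}4$, Hardy's inequality yields $w=0$.

Suppose now that $\nu\neq0$. The function $\rho=\nu\cdot u$ is positive outside a ball. Replacing the component of $u$ along $\nu$ by its modulus therefore produces another local minimizer. Hence $|\rho|$ is superharmonic, and so locally bounded away from zero. Since $\rho\in W^{1,2}_{\rm loc}$, it follows that $\rho=|\rho|$. No equator lies in an open hemisphere, so $u$ is smooth by Theorem \ref{main}.

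Given $A\in SO(7)$, let $\tilde A\in SO(k+1)$ satisfy $\tilde AN=NA$ and fix $(\Ran N)^\perp$ pointwise. The map $\tilde u(x)=\tilde Au(A^{-1}x)$ also satisfies \eqref{expansion}. Following \cite{JK1}, put
\[
\tilde\rho=\nu\cdot\tilde u,\qquad s=\tfrac12|u-\tilde u|^2,\qquad\theta=\frac{s}{\rho\tilde\rho}.
\]
By \eqref{HM}, $\Delta s=|\nabla(u-\tilde u)|^2-(|\nabla u|^2+|\nabla\tilde u|^2)s$. Moreover $|\nabla s|^2\leq2s|\nabla(u-\tilde u)|^2$. On the set $\{s>0\}$ we thus have
\[
\Delta\log\theta\geq-\tfrac12|\nabla\log s|^2+|\nabla\log\rho|^2+|\nabla\log\tilde\rho|^2\geq-\tfrac12\nabla\log(s\rho\tilde\rho)\cdot\nabla\log\theta .
\]
By \eqref{expansion}, $\theta\to0$ at infinity. The strong maximum principle then forces $\theta\equiv0$.

Hence $u$ is $SO(7)$-equivariant. Its component in $\Ran N$ is a radial multiple of $Nx$. The other component is a regular radial solution of the linear equation $\Delta\psi+|\nabla u|^2\psi=0$, so it is everywhere a multiple of $a=u(0)$. Now \eqref{HM} reduces to the equation in \eqref{ode}. Its nonzero regular solutions vanishing at the origin are $\pm\vartheta(\lambda r)$ with $\lambda>0$, and the sign can be absorbed in $N$.
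\end{proof}

\appendix

\section{An inequality for vector fields on the sphere}

The following lemma holds for arbitrary maps. Decompositions of this kind are familiar from Korn type inequalities on spheres, see for instance \cite{LZ}.

\begin{lemma}\label{korn}
Let $v\in C^\infty(S^6;\R^7)$. Write $v=\bar v+Tx+\xi$, with $\xi$ orthogonal to the affine functions, and $v=\varphi x+\beta$, with $\beta$ tangent to $S^6$. Let $T^\circ$ be the symmetric trace-free part of $T$, with Hilbert--Schmidt norm $|T^\circ|$. Then
\[
2\av{\beta\cdot\nabla\varphi}+\tfrac14\|\varphi-\av\varphi\|^2\leq\tfrac35\left(\|\nabla\xi\|^2-6\|\xi\|^2\right)+\tfrac{12}5|\bar v|^2+0.51\,|T^\circ|^2 .
\]
\end{lemma}

\begin{proof}
Call the left side $\mathcal A$, and let
\[
D=\|\nabla v\|^2-6\|v\|^2=\|\nabla\xi\|^2-6\|\xi\|^2-6|\bar v|^2 .
\]
We must show that $\mathcal A-\frac35D\leq6|\bar v|^2+0.51|T^\circ|^2$.

With $\nabla\beta$ the covariant derivative, $|\nabla v|^2=|\nabla\varphi-\beta|^2+|\nabla\beta+\varphi g|^2$. Integrating and using Bochner's formula, with ${\rm Ric}=5g$, we get
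\[
D=\|\nabla\varphi\|^2-4\av{\beta\cdot\nabla\varphi}+\av{\beta\cdot(\Delta_H-10)\beta},
\]
where $\Delta_H\geq0$ is the Hodge Laplacian. Let $\{Y_\alpha\}$ be an orthonormal basis of nonconstant spherical harmonics, with eigenvalues $\lambda_\alpha$. Expand
\[
\varphi=\av\varphi+\sum_\alpha\frac{p_\alpha}{\sqrt{\lambda_\alpha}}Y_\alpha,\qquad\beta=\beta_0+\sum_\alpha\frac{q_\alpha}{\sqrt{\lambda_\alpha}}\nabla Y_\alpha,\qquad\dive\beta_0=0 .
\]
On divergence free fields $\Delta_H\geq10$, with equality for Killing fields. Therefore
\[
\mathcal A-\tfrac35D\leq\sum_\alpha R_{\lambda_\alpha}(p_\alpha,q_\alpha),\qquad
R_\lambda(p,q)=-\left(\tfrac35-\tfrac1{4\lambda}\right)p^2+\tfrac{22}5pq-\tfrac35(\lambda-10)q^2 .
\]

If $\lambda\geq24$, then $R_\lambda\leq0$, because $(\frac35-\frac1{96})\cdot\frac{42}5>(\frac{11}5)^2$.

If $\lambda=14$, then $Y=x\cdot Cx$ with $C$ symmetric and trace-free, $|C|^2=\frac{63}2$, and $Cx=Yx+\frac12\nabla Y$. Thus $\frac17\,T\cdot C=\av{v\cdot Cx}=(p+7q)/\sqrt{14}$. Summing over this eigenspace gives $|T^\circ|^2=\frac19\sum(p_\alpha+7q_\alpha)^2$. Moreover,
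\[
\tfrac{0.51}9(p+7q)^2-R_{14}(p,q)\geq0.638\,p^2-3.61\,|pq|+5.17\,q^2\geq0 .
\]

If $\lambda=6$, we take $Y=\sqrt7x_j$. Then $\bar v_j=\av{\varphi x_j+\beta\cdot\nabla x_j}=(p+6q)/\sqrt{42}$, so $6|\bar v|^2=\frac17\sum(p_\alpha+6q_\alpha)^2$. Moreover,
\[
\tfrac17(p+6q)^2-R_6(p,q)\geq0.7\,p^2-2.7\,|pq|+2.7\,q^2\geq0 .
\]
Adding the three contributions proves the lemma.
\end{proof}

\section{Asymptotics at infinity}

We use the standard method for cones whose Jacobi fields are integrable, see \cite[Chapter 3]{Si2}. Below, a bound $O(|x|^{-\alpha})$ includes the bound $O(|x|^{-\alpha-1})$ for the gradient.

\begin{lemma}\label{asymptotics}
Let $u:\R^7\to S^k$, $k\geq10$, be a local minimizer with $\int_{B_R}|\nabla u|^2\leq CR^5$, such that the link of every blow-down is an equator. Then, after a translation, \eqref{expansion} holds with $\nu\perp\Ran N$ and either $\gamma=2$, $\nu\neq0$, or $\gamma=3$.
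\end{lemma}

\begin{proof}
Let $\mathcal M$ be the compact manifold of equators, and put $v(t)=u(\mathrm e^t\,\cdot)|_{S^6}$. By Proposition \ref{known}, as $t\to\infty$ the distance of $v(t)$ from $\mathcal M$ and the derivative $v_t$ tend to zero in every $C^l$ norm. Let $\mathcal E(v)=\frac12\|\nabla v\|^2$, with gradient $\mathcal E'(v)=-\Delta v-|\nabla v|^2v$. Then \eqref{HM} becomes $(v_{tt})^\top+5v_t=\mathcal E'(v)$.

At an equator $Nx$, the Jacobi operator $\mathcal J$ is $-\Delta-6$ on fields orthogonal to $\Ran N$, and $\Delta_H-10$ on fields tangent to the equator. Its negative eigenvalues are $-6$, on constant vectors $\nu\perp\Ran N$, and $-4$, on the fields $N\nabla(c\cdot x)$. Its kernel is spanned by the fields $x_j\nu$ and by the Killing fields, so it equals the tangent space of $\mathcal M$. Thus $\mathcal M$ is a nondegenerate critical manifold, and $|\mathcal E(v)-3|\leq C\|\mathcal E'(v)\|^2$ near $\mathcal M$.

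The derivative of $\mathcal E(v)-\frac12\|v_t\|^2$ is $5\|v_t\|^2$. For large $t$ we deduce
\[
5\int_t^\infty\|v_t\|^2=3-\mathcal E(v)+\tfrac12\|v_t\|^2\leq C\left(\|v_t\|^2+\|v_{tt}\|^2\right)\leq C\int_{t-1}^{t+1}\|v_t\|^2 .
\]
The last step is the interior estimate for the linear elliptic system solved by $v_t$. It follows that $\int_t^\infty\|v_t\|^2$ decays exponentially. So, for some equator $y=Nx$ and some $\alpha>0$, the difference $w=v-y$ and its derivatives are $O(\mathrm e^{-\alpha t})$.

Let $W=w-(y\cdot w)y$. Since $y\cdot w=-\frac12|w|^2$, projecting the equation onto $y^\perp$ gives
\[
W_{tt}+5W_t-\mathcal JW=O(\mathrm e^{-2\alpha t}).
\]
The decaying modes of the left side are $\mathrm e^{-\gamma t}\Phi$, where $\gamma>0$ and $\mathcal J\Phi=\gamma(\gamma-5)\Phi$. The exponents below $4$ are $\gamma=1$, with $\Phi=N\nabla(c\cdot x)$, and $\gamma=2,3$, with $\Phi=\nu$. Let $\alpha'\in(\alpha,2\alpha)$ be different from every exponent. By expansion in eigenfields of $\mathcal J$ and elliptic estimates, $w$ is a sum of modes with $\alpha\leq\gamma<\alpha'$ and of a remainder $O(\mathrm e^{-\alpha't})$.

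Iterating, we find $w=\mathrm e^{-t}N\nabla(c\cdot x)+O(\mathrm e^{-3t/2})$. The first term is the derivative of $Nx/|x|$ in the direction $c$, and a translation removes it. One more step gives $w=\mathrm e^{-2t}\nu+O(\mathrm e^{-5t/2})$. If this $\nu$ vanishes, a last step gives $w=\mathrm e^{-3t}\nu+O(\mathrm e^{-7t/2})$ with a new $\nu$.
\end{proof}

\end{document}
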